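\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hb}{\hat\beta}
\newcommand{\hg}{\hat\gamma}
\newcommand{\hd}{\hat\delta}

\begin{document}

\title[A Harris inequality for the Ising model]{Smoothing effect of bond disorder on the Ising transition: a Harris inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising ferromagnet on $\Z^d$ with IID couplings of arbitrary non--degenerate law, bond dilution included. We prove that the square root of the free energy gained by switching on a magnetic field is a Lipschitz function of the inverse temperature, uniformly in the field. It follows that the spontaneous magnetization and the susceptibility satisfy $m^*(\beta_c+t)^2\le Ct^2\chi(\beta_c-t)$, so that their critical exponents, if they exist, obey $2\hb+\hg\ge2$. This is the magnetic form of the Harris inequality $\ha\le0$. It holds in every dimension and at every disorder strength, and no correlation length or hyperscaling hypothesis enters. The accepted critical behavior of the pure model in dimensions $3$ and $4$ violates it. For the specific heat itself we prove, with no scaling assumption, the weaker bound $\ha\le1/2$. The main tool is a correlation inequality for the disorder--averaged Gibbs measure.
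\end{abstract}

\maketitle

\section{Introduction and model}

In 1974 Harris \cite{Harris} argued that a ferromagnet whose specific heat diverges with an exponent $\ha>0$ cannot keep its critical behavior once the couplings are made random. The argument suggests that the singular part of the free energy of a disordered system is at most quadratic in the distance from the critical point: $\ha\le 0$. For polymer pinning models this quadratic bound was proved by Giacomin and Toninelli \cite{GT}, and the question of disorder relevance has since been understood in great detail for those models \cite{Alexander,DGLT,BL}.

Much less is known for the ferromagnets that Harris had in mind. The theorem of Aizenman and Wehr \cite{AW} excludes a latent heat in dimension $d\le2$, but gives no exponent. Chayes, Chayes, Fisher and Spencer \cite{CCFS1,CCFS2} proved that the correlation length exponent of the disordered Ising model satisfies $\nu\ge2/d$. To turn this into a statement about thermodynamic functions one needs the hyperscaling relation $2-\ha=d\nu$, which is unproven for $d=3$ and is not expected to hold for $d>4$. Recent preprints \cite{OAI} obtain fine results for weak disorder in $d=2$, where $\ha=0$. To our knowledge, no inequality of Harris type was available for the thermodynamic exponents in $d=3$, the main case of physical interest.

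Here we prove such an inequality, in every dimension. The proof in \cite{GT} relies on a special feature of pinning models: the free energy vanishes identically in one phase, and this limits what the polymer can gain from atypical stretches of disorder. The Ising model has no such phase. What replaces it is an upper bound on the sample--to--sample fluctuations of the magnetization. In the high temperature expansion, correlations are carried by paths which repel each other. Averaging over the couplings adds an attraction between the paths, and we show that the attraction never prevails. In the opposite direction, the fluctuations cannot be small if the magnetization is very sensitive to the temperature, because random couplings contain a random shift of the temperature. Our results come from comparing the two bounds.

\subsection{The random bond Ising model}
Let $\Lambda=\Lambda_N=\{1,\dots,N\}^d$ and let $E$ be the set of its nearest neighbor edges, so that $|E|\le d|\Lambda|$. For $\sigma\in\{-1,1\}^\Lambda$ and $A\subset\Lambda$ put $\sigma_A=\prod_{x\in A}\sigma_x$. Edges are regarded as sets of two points, and we write
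\[
M=\sum_{x\in\Lambda}\sigma_x,\qquad U=\sum_{e\in E}\sigma_e .
\]
For $\beta>0$ and $h\ge0$ the partition function is
\begin{equation}\label{eq:Z}
Z_{N}=\sum_\sigma\exp\Big(\beta\sum_{e\in E}J_e\sigma_e+hM\Big),
\end{equation}
and $\av{\cdot}$ is the corresponding Gibbs average. The couplings $J_e$ are independent copies of a random variable $J$, and $\E$, $\Var$, $\Cov$ refer to their law. Throughout the paper we assume only that
\begin{equation}\label{eq:hyp}
J\ge0,\qquad \E J<\infty,\qquad J\text{ is not almost surely constant.}
\end{equation}

We use three classical inequalities.
\begin{itemize}
\item Griffiths' inequalities \cite{KS}: for non--negative couplings and fields, $\av{\sigma_A}\ge0$ and $\av{\sigma_A\sigma_B}\ge\av{\sigma_A}\av{\sigma_B}$. In particular $\av{\sigma_A}$ is non--decreasing in each coupling and in each field.
\item The GHS inequality \cite{GHS}: $\av{\sigma_x}$ is a concave function of $h\ge0$.
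\item The inequality of T.~E.~Harris \cite{TEH}: a non--increasing and a non--decreasing function of independent variables have non--positive covariance.
\end{itemize}

Set
\[
f_N(\beta,h)=\frac{\E\log Z_N}{|\Lambda|},\qquad m_N(\beta,h)=\partial_hf_N(\beta,h)=\frac{\E\av{M}}{|\Lambda|}.
\]
It is standard that the {\sl quenched free energy} $f=\lim_Nf_N$ exists. The functions $m_N(\beta,\cdot)$ are concave and bounded, hence equicontinuous on compact subsets of $(0,\infty)$. Therefore $m=\partial_hf$ exists for $h>0$, and $m=\lim_Nm_N$. Note that $m_N(\beta,0)=0$ and $\tanh h\le m_N\le1$. The spontaneous magnetization, the susceptibility and the critical point are
\[
m^*(\beta)=\lim_{h\searrow0}m(\beta,h),\qquad
\chi(\beta)=\lim_{h\searrow0}\frac{m(\beta,h)}h\in[1,\infty],
\]
and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. By monotonicity and concavity,
\begin{equation}\label{eq:sandwich}
m^*(\beta)\le m(\beta,h)\le h\chi(\beta).
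\end{equation}
The free energy gained by switching on the field is
\[
F(\beta,h)=f(\beta,h)-f(\beta,0)=\int_0^hm(\beta,s)\,ds,
\]
and $F_N$ is defined from $f_N$ in the same way. Its Legendre transform
\[
\Gamma(\beta,\mu)=\sup_{h\ge0}\big(h\mu-F(\beta,h)\big)
\]
is the free energy cost of imposing the magnetization $\mu$ in zero field.

\section{Smoothing of the ferromagnetic transition}

The law of the disorder enters our estimates through the function
\begin{equation}\label{eq:kappa}
\kappa(\beta)=\frac{4\,\E\big[J\cosh^{-2}(\beta J)\big]}{\sqrt{\Var(\tanh\beta J)}},
\end{equation}
which by \eqref{eq:hyp} is finite and continuous on $(0,\infty)$. Fix a compact interval $I\subset(0,\infty)$ and put
\[
L=\sqrt{6d}\,\max_{\beta\in I}\kappa(\beta).
\]

\begin{theorem}\label{th:main}
In every dimension $d$, for all $\beta<\beta'$ in $I$ and all $0<h\le1$,
\begin{align}
0&\le\sqrt{F(\beta',h)}-\sqrt{F(\beta,h)}\le L(\beta'-\beta),\label{eq:mainF}\\
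0&\le\sqrt{h\,m(\beta',h)}-\sqrt{h\,m(\beta,h)}\le L(\beta'-\beta).\label{eq:mainm}
\end{align}
\end{theorem}

The point is that $L$ does not depend on $h$, so the bounds apply arbitrarily close to the critical point. They have the following consequences in zero field.

\begin{cor}\label{cor:quad}
For all $\beta<\beta'$ in $I$,
\begin{align}
\Gamma\big(\beta,\tfrac12m^*(\beta')\big)&\le L^2(\beta'-\beta)^2,\label{eq:Landau}\\
m^*(\beta')&\le4L(\beta'-\beta)\sqrt{\chi(\beta)}.\label{eq:mchi}
\end{align}
\end{cor}

Take $\beta=\beta_c$ and $\beta'=\beta_c+t$ in \eqref{eq:Landau}. Scaling theory predicts that the left--hand side is of order $t^{2-\ha}$. So \eqref{eq:Landau} is a counterpart for ferromagnets of the quadratic bound of \cite{GT}, and like that bound it presupposes no exponent. From \eqref{eq:mchi} with $\beta'=\beta_c$ we also see that $m^*(\beta_c)=0$ as soon as $\liminf_{t\searrow0}t^2\chi(\beta_c-t)=0$.

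Suppose now that $0<\beta_c<\infty$. The exponents $\hb,\hg\in[0,\infty)$ and $\hd\in[1,\infty)$ are defined, when they exist, by
\[
m^*(\beta_c+t)=t^{\hb+o(1)},\qquad \chi(\beta_c-t)=t^{-\hg+o(1)},\qquad m(\beta_c,h)=h^{1/\hd+o(1)},
\]
as $t\searrow0$ and $h\searrow0$.

\begin{cor}[Harris inequalities]\label{cor:exp}
Each of the inequalities
\begin{equation}\label{eq:exp}
2\hb+\hg\ge2,\qquad \hb(\hd+1)\ge2,\qquad \hg(\hd+1)\ge2(\hd-1)
\end{equation}
holds whenever the two exponents appearing in it exist. Moreover, suppose that for some $\ha\in\R$ and $\Delta>0$ the limit
\begin{equation}\label{eq:widom}
\Phi(x,y)=\lim_{t\searrow0}t^{\ha-2}F(\beta_c+xt,\,yt^\Delta)
\end{equation}
exists and is finite for all $x\in\R$ and $y>0$, and that $\Phi(\cdot,y)$ is non--constant for some $y$. Then $\ha\le0$.
\end{cor}

Under the usual scaling relations each inequality in \eqref{eq:exp} is equivalent to $\ha\le0$. The next statement is a finite volume version in zero field. Let
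\[
\chi_N=\frac{\E\av{M^2}}{|\Lambda|},\qquad
\chi_N^{(4)}=\frac{\E\big[3\av{M^2}^2-\av{M^4}\big]}{|\Lambda|}\qquad(h=0)
\]
be the linear and the non--linear susceptibility.

\begin{theorem}\label{th:zero}
For $h=0$, every $N$ and every $\beta\in I$,
\[
\Var\av{M^2}\le\tfrac13|\Lambda|\,\chi_N^{(4)}\qquad\text{and}\qquad(\partial_\beta\chi_N)^2\le L^2\chi^{(4)}_N .
\]
\end{theorem}

Our last result concerns the energy.

\begin{theorem}\label{th:energy}
Assume in addition that $J\le J_+<\infty$. Then $f(\cdot,0)$ is continuously differentiable, and if $0<t\le1$ and $\beta,\beta+t\in I$,
\[
0\le\partial_\beta f(\beta+t,0)-\partial_\beta f(\beta,0)\le2L(1+dJ_+)\sqrt{t\,m(\beta+t,t)}.
\]
In particular the energy is H\"older continuous with exponent $1/2$, in every dimension.
\end{theorem}

\begin{rem}
Corollary \ref{cor:exp} establishes the relevance half of the Harris criterion in the following form: if the pure model has $2\hb+\hg<2$, then no law satisfying \eqref{eq:hyp} gives the same pair of exponents. In $d=3$ the accepted pure value is $2\hb+\hg\approx1.89$, see Appendix \ref{app:pure}. Simulations of the disordered model give about $2.05$ \cite{HPPV}, so there is little room left in \eqref{eq:exp}. The mean field exponents give equality.

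If $J=1+\varepsilon\omega$, with $\omega$ bounded and of unit variance, then $\kappa(\beta)\sim4/(\beta\varepsilon)$ as $\varepsilon\to0$. Pure power laws with $\ha=2-2\hb-\hg>0$ then contradict \eqref{eq:mchi} once $t\ll\varepsilon^{2/\ha}$. This is the crossover scale that Harris' argument predicts.
\end{rem}

\begin{rem}
The closest earlier result is the bound $\nu\ge2/d$ of \cite{CCFS1,CCFS2}. It does not imply \eqref{eq:exp}, since the known inequalities between $\nu$ and the thermodynamic exponents bound $d\nu$ from below \cite{Sokal}. The argument behind it shows that a quantity determined by the disorder in a volume $V$ cannot change appreciably in a temperature window much narrower than $V^{-1/2}$. Theorem \ref{th:main} says that for the magnetization of the infinite system one can take $V=1/(hm)$, whatever the correlation length is. For Bernoulli percolation, fluctuation bounds of a similar nature were found in \cite{AKN,Newman86}. There a finite cluster depends only on the variables that it touches, and no such locality holds for the Ising model.
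\end{rem}

\begin{rem}
We do not prove $\ha\le0$ for the exponent defined directly by the zero field specific heat. For that exponent Theorem \ref{th:energy} gives $\ha\le1/2$, and the step to $\ha\le0$ requires a scaling hypothesis. What we do control is the difference between the specific heats at fixed field and at fixed magnetization. By \eqref{eq:diff} below,
\[
\frac{(\partial_\beta m_N)^2}{\partial_hm_N}\le L^2\,\frac{m_N}{h\,\partial_hm_N}.
\]
On a power law isotherm the last ratio is the constant $\hd$, whereas in a pure system with $\ha>0$ the left--hand side is expected to diverge like the specific heat.
\end{rem}

\begin{rem}
The finite volume estimates hold on any graph of bounded degree, with constants depending on the maximal degree. They do use that distinct edges carry independent couplings, so site dilution and layered disorder are not covered.
\end{rem}

\section{Proof of the smoothing effect}

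\subsection{Two bounds on the disorder fluctuations}
Everything rests on the following inequalities for the averaged measure $\E\av{\cdot}$.

\begin{theorem}\label{th:key}
Let $h>0$ and $\theta=1+\coth h$. Then
\begin{align}
\E\av{M^2}-\big(\E\av{M}\big)^2&\le\theta\,\E\av{M},\label{eq:keyM}\\
\E\av{U^2}-\big(\E\av{U}\big)^2&\le8d^2\theta\,\E\av{M}.\label{eq:keyU}
\end{align}
If $h=0$, then
\begin{equation}\label{eq:key4}
\E\av{M^4}\le3\big(\E\av{M^2}\big)^2 .
\end{equation}
\end{theorem}

For deterministic couplings \eqref{eq:keyM} follows from the GHS inequality, and \eqref{eq:key4} is a case of Newman's Gaussian inequality \cite{Newman75}. Such bounds are in general destroyed by averaging. For instance, if all the couplings were equal to one random variable, the left--hand side of \eqref{eq:keyM} would be of order $|\Lambda|^2$. The content of Theorem \ref{th:key} is that they survive averaging over {\sl independent} couplings. Since
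\begin{equation}\label{eq:total}
\Var\av{X}\le\E\av{X^2}-\big(\E\av{X}\big)^2
\end{equation}
for every observable $X$, it bounds the sample--to--sample fluctuations from above.

The bound from below is a Cauchy--Schwarz estimate of a familiar kind; compare \cite{SS,CCFS1}.

\begin{lemma}\label{lem:CS}
Let $h\ge0$ and let $X$ be a linear combination of the $\sigma_A$ with non--negative deterministic coefficients. Then
\[
0\le\partial_\beta\E\av{X}\le\kappa(\beta)\sqrt{d|\Lambda|\,\Var\av{X}}.
\]
\end{lemma}

\begin{proof}
Regard $\av{X}$ as a function of the variables $t_e=\tanh(\beta J_e)\in[0,1)$. Let $\av{\cdot}^e$ be the Gibbs average with $J_e$ set to zero. Since $\exp(\beta J_e\sigma_e)$ is proportional to $1+t_e\sigma_e$,
\[
\av{X}=\frac{\av{X}^e+t_e\av{X\sigma_e}^e}{1+t_e\av{\sigma_e}^e},\qquad
\frac{\partial\av{X}}{\partial t_e}=\frac{c_e}{(1+t_e\av{\sigma_e}^e)^2},
\]
where $c_e=\av{X\sigma_e}^e-\av{X}^e\av{\sigma_e}^e$ is independent of $J_e$. By Griffiths' inequalities $c_e\ge0$ and $0\le\av{\sigma_e}^e\le1$. Hence
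\begin{equation}\label{eq:slope}
\tfrac14c_e\le\frac{\partial\av{X}}{\partial t_e}\le c_e.
\end{equation}
The upper bound and the chain rule give
\[
0\le\partial_\beta\E\av{X}\le\E\big[J\cosh^{-2}(\beta J)\big]\sum_{e\in E}\E c_e .
\]
Let $v=\Var(\tanh\beta J)$. Conditionally on the other couplings, $\av{X}-c_et_e/4$ is a non--decreasing function of $t_e$, by \eqref{eq:slope}. Therefore $\Cov(\av{X},t_e)\ge v\,\E c_e/4$, and
\[
\frac v4\sum_{e\in E}\E c_e\le\Cov\Big(\av{X},\sum_{e\in E}t_e\Big)\le\sqrt{|E|\,v\,\Var\av{X}}.
\]
The claim follows from \eqref{eq:kappa} and $|E|\le d|\Lambda|$.
\end{proof}

We now deduce the results of Section 2. Theorem \ref{th:key} is proved afterwards.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $0<h\le1$, so that $\theta\le2+1/h\le3/h$. Lemma \ref{lem:CS} with $X=M$, together with \eqref{eq:total} and \eqref{eq:keyM}, gives
\begin{equation}\label{eq:diff}
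0\le\partial_\beta m_N(\beta,h)\le\kappa(\beta)\sqrt{\frac{3d\,m_N(\beta,h)}{h}} .
\end{equation}
Thus $0\le\partial_\beta\sqrt{hm_N}\le L$ on $I$. Integrating in $\beta$ and letting $N\to\infty$ proves \eqref{eq:mainm}.

Next, integrate \eqref{eq:diff} over the field, using $m_N(\beta,s)\le m_N(\beta,h)$ for $s\le h$:
\begin{equation}\label{eq:dF}
0\le\partial_\beta F_N(\beta,h)\le2\kappa(\beta)\sqrt{3d\,h\,m_N(\beta,h)} .
\end{equation}
By concavity $hm_N\le2F_N$. Hence $0\le\partial_\beta\sqrt{F_N}\le\kappa(\beta)\sqrt{6d}\le L$, and \eqref{eq:mainF} follows in the same way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quad}]
Write $\mu=m^*(\beta')$ and $a=L(\beta'-\beta)$. For $h\ge1$ we have $m(\beta,h)\ge\tanh1>\mu/2$, so the supremum defining $\Gamma(\beta,\mu/2)$ can be restricted to $h\le1$. For such $h$ put $y=\sqrt{h\mu}$. Then $F(\beta',h)\ge y^2$, and \eqref{eq:mainF} gives $F(\beta,h)\ge(y-a)_+^2$. Therefore
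\[
\Gamma(\beta,\mu/2)\le\sup_{y\ge0}\Big(\frac{y^2}2-(y-a)_+^2\Big)=a^2 .
\]
For \eqref{eq:mchi} we may assume $\mu>0$ and $\chi(\beta)<\infty$. By \eqref{eq:sandwich} and \eqref{eq:mainm},
\[
\sqrt{h\mu}\le h\sqrt{\chi(\beta)}+a\qquad(0<h\le1).
\]
The choice $h=\mu/(4\chi(\beta))$ yields $\mu\le4a\sqrt{\chi(\beta)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Choose $I$ with $\beta_c$ in its interior. The first inequality in \eqref{eq:exp} is \eqref{eq:mchi} with $\beta=\beta_c-t$ and $\beta'=\beta_c+t$.

For the second, fix $b>\hb\hd$ and let $h=t^b$. For small $t$ we have $m(\beta_c,h)\le m^*(\beta_c+t)/4$. Then \eqref{eq:sandwich} and \eqref{eq:mainm} give $\sqrt{h\,m^*(\beta_c+t)}\le2Lt$, so $b+\hb\ge2$. Now let $b\searrow\hb\hd$.

For the third, given a small $h$ let $t=\sqrt{h\,m(\beta_c,h)}/(2L)$. By \eqref{eq:sandwich} and \eqref{eq:mainm},
\[
\sqrt{h\,m(\beta_c,h)}\le h\sqrt{\chi(\beta_c-t)}+Lt,
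\]
that is, $\chi(\beta_c-t)\ge m(\beta_c,h)/(4h)$. Comparing powers of $h$ gives $\hg(1+1/\hd)/2\ge1-1/\hd$.

Finally, \eqref{eq:mainF} and \eqref{eq:widom} imply
\[
\big|\sqrt{\Phi(x',y)}-\sqrt{\Phi(x,y)}\big|\le L|x'-x|\,\liminf_{t\searrow0}t^{\ha/2}.
\]
If $\ha>0$, then $\Phi(\cdot,y)$ is constant for every $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:zero}]
By \eqref{eq:key4},
\[
3\Var\av{M^2}=3\E\big[\av{M^2}^2\big]-3\big(\E\av{M^2}\big)^2\le3\E\big[\av{M^2}^2\big]-\E\av{M^4}=|\Lambda|\chi_N^{(4)} .
\]
Lemma \ref{lem:CS} with $X=M^2$ then gives $(\partial_\beta\chi_N)^2\le d\kappa(\beta)^2\chi^{(4)}_N/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:energy}]
Let $0<h\le1$. The thermal covariances of the $\sigma_e$ are non--negative, so
\[
|\Lambda|\,\partial_\beta^2f_N=\sum_{e,e'\in E}\E\Big[J_eJ_{e'}\big(\av{\sigma_e\sigma_{e'}}-\av{\sigma_e}\av{\sigma_{e'}}\big)\Big]\le J_+\,\partial_\beta\E\av{U}.
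\]
Lemma \ref{lem:CS} with $X=U$, together with \eqref{eq:total} and \eqref{eq:keyU}, gives
\[
\partial_\beta^2f_N(\beta,h)\le2dJ_+L\sqrt{m_N(\beta,h)/h}.
\]
Using \eqref{eq:dF} and the monotonicity of $m_N$ in $\beta$, we get
\begin{align*}
\partial_\beta f_N(\beta+t,0)-\partial_\beta f_N(\beta,0)
&\le\partial_\beta f_N(\beta+t,h)-\partial_\beta f_N(\beta,h)+\partial_\beta F_N(\beta,h)\\
&\le2L\Big(\frac{dJ_+t}{\sqrt h}+\sqrt h\Big)\sqrt{m_N(\beta+t,h)} .
\end{align*}
The left--hand side is non--negative by convexity. Take $h=t$. The functions $\partial_\beta f_N(\cdot,0)$ are then seen to be equicontinuous on $I$, and they are uniformly bounded. Hence they converge uniformly to $\partial_\beta f(\cdot,0)$, and the inequality passes to the limit.
\end{proof}

\subsection{Paths in the high temperature expansion}
We use a version of the backbone expansion of Aizenman \cite{A82} and of Aizenman and Fern\'andez \cite{AF}. Lemmas \ref{lem:exp} and \ref{lem:K} are variants of facts found in those papers, and we prove them for completeness. The disorder plays a role only in Lemma \ref{lem:dec}.

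Add to $\Lambda$ a ghost vertex $g$, joined to every $x\in\Lambda$ by an edge $\{x,g\}$. Let $\cG$ be the set of all edges, lattice and ghost. Put $t_e=\tanh(\beta J_e)$ for $e\in E$. For $e=\{x,g\}$ put $t_e=\tanh h$ and $\sigma_e=\sigma_x$.

For $D\subset\cG$ let $\av{\cdot}_D$ be the Gibbs average with weight $\prod_{e\in D}(1+t_e\sigma_e)$, so that $\av{\cdot}_\cG=\av{\cdot}$. For $H\subset\cG$ let $\partial H$ be the set of points {\sl of $\Lambda$} that belong to an odd number of edges of $H$. Expanding the product gives
\begin{equation}\label{eq:HT}
\av{\sigma_A}_D=\frac{\Xi_A(D)}{\Xi(D)},\qquad
\Xi_A(D)=\sum_{H\subset D:\ \partial H=A}\ \prod_{e\in H}t_e,\qquad \Xi=\Xi_\emptyset .
\end{equation}
Also, for $B\subset D$,
\begin{equation}\label{eq:ratio}
\frac{\Xi(D)}{\Xi(D\setminus B)}=\Big\langle\prod_{e\in B}(1+t_e\sigma_e)\Big\rangle_{D\setminus B}.
\end{equation}

Fix a total order $\preceq$ on $\cG$ in which the ghost edges come first. Consider a sequence $\gamma=(w_0,\dots,w_n)$, $n\ge0$, with $w_i\ne g$ for $i<n$ and $e_i=\{w_{i-1},w_i\}\in D$ for $1\le i\le n$. Define $B_0=\emptyset$ and
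\[
B_i=B_{i-1}\cup\{e\in D:\ w_{i-1}\in e,\ e\preceq e_i\}.
\]
We call $\gamma$ a {\sl trail} in $D$ if $e_i\notin B_{i-1}$ for every $i$. In that case we write $\bar\gamma=B_n$ and
\begin{equation}\label{eq:rho}
\rho_D(\gamma)=\Big(\prod_{i=1}^nt_{e_i}\Big)\frac{\Xi(D\setminus\bar\gamma)}{\Xi(D)} .
\end{equation}
For a set of vertices $T$ and $w\in T$, let $\cT_D(x,w;T)$ be the set of trails in $D$ from $x$ to $w$ that meet $T$ only at their last point. Enlarging $T$ can only shrink this set. Neither $\cT_D(x,w;T)$ nor $\bar\gamma$ depends on the couplings. We drop the subscript when $D=\cG$.

\begin{lemma}\label{lem:exp}
Let $x\in A\subset\Lambda$ and $T=(A\setminus\{x\})\cup\{g\}$. Then
\begin{equation}\label{eq:expansion}
\av{\sigma_A}_D=\sum_{w\in T}\ \sum_{\gamma\in\cT_D(x,w;T)}\rho_D(\gamma)\,\av{\sigma_{A\setminus\{x,w\}}}_{D\setminus\bar\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
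Given $H\subset D$ with $\partial H=A$, build a trail as follows. Start from $w_0=x$. As long as $w_{i-1}\notin T$, let $e_i$ be the smallest edge of $H\setminus B_{i-1}$ that contains $w_{i-1}$.

Such an edge exists. Indeed, by construction $H\cap B_{i-1}=\{e_1,\dots,e_{i-1}\}$. If $w_{i-1}=x$, this vertex has odd degree in $H$ and belongs to an even number of the edges already crossed. If $w_{i-1}\ne x$, it has even degree in $H$ and belongs to an odd number of them. Since no edge is crossed twice, the procedure ends at some $w\in T$.

A trail $\gamma\in\cT_D(x,w;T)$ is the outcome if and only if $H\cap\bar\gamma=\{e_1,\dots,e_n\}$. In that case $H\setminus\bar\gamma$ is an arbitrary subset of $D\setminus\bar\gamma$ with $\partial(H\setminus\bar\gamma)=A\setminus\{x,w\}$. Summing over $H$ in \eqref{eq:HT} gives \eqref{eq:expansion}.
\end{proof}

In particular,
\begin{equation}\label{eq:onepoint}
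\av{\sigma_x}_D=\sum_{\gamma\in\cT_D(x,g;\{g\})}\rho_D(\gamma).
\end{equation}
For $x,y\in\Lambda$ define
\[
K_D(x,y)=\sum_{\gamma\in\cT_D(x,y;\{y,g\})}\rho_D(\gamma),
\]
so that $K_D(x,x)=1$.

\begin{lemma}\label{lem:K}
If $h>0$, then for every $D\subset\cG$ and $x\in\Lambda$,
\[
\sum_{y\in\Lambda:\ \{y,g\}\in D}K_D(x,y)\le\theta\,\av{\sigma_x}_D .
\]
\end{lemma}

\begin{proof}
Let $e=\{y,g\}\in D$ and $\gamma\in\cT_D(x,y;\{y,g\})$. No step of $\gamma$ starts from $y$ or $g$, so $e\notin\bar\gamma$. Appending the step from $y$ to $g$ gives a trail $\gamma^+\in\cT_D(x,g;\{g\})$. Since $e$ is the smallest edge at $y$, we have $\overline{\gamma^+}=\bar\gamma\cup\{e\}$. By \eqref{eq:ratio},
\[
\rho_D(\gamma^+)=\frac{t_e\,\rho_D(\gamma)}{1+t_e\av{\sigma_y}_{D\setminus\overline{\gamma^+}}}\ge\frac{\tanh h}{1+\tanh h}\,\rho_D(\gamma)=\frac{\rho_D(\gamma)}\theta .
\]
The map $(y,\gamma)\mapsto\gamma^+$ is injective, and \eqref{eq:onepoint} concludes the proof.
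\end{proof}

The next lemma is where the repulsion beats the attraction induced by the disorder. The weight of a trail {\sl decreases} when the couplings off $\bar\gamma$ increase, while the correlations in the rest of the graph increase.

\begin{lemma}\label{lem:dec}
Let $B\subset\cG$ be deterministic, and let
\[
W=\varphi\,\frac{\Xi(\cG\setminus B)}{\Xi(\cG)},
\]
where $\varphi\ge0$ is a bounded function of $(t_e)_{e\in B}$. Then, for every $A\subset\Lambda$,
\[
\E\big[W\av{\sigma_A}_{\cG\setminus B}\big]\le\E[W]\;\E\av{\sigma_A}.
\]
\end{lemma}

\begin{proof}
Condition on $(t_e)_{e\in B}$. By \eqref{eq:ratio} and Griffiths' inequalities, $W$ is a non--increasing function of the remaining variables, which are still independent. On the other hand $\av{\sigma_A}_{\cG\setminus B}$ is a non--decreasing function of them, and it does not depend on $(t_e)_{e\in B}$. The inequality of T.~E.~Harris gives
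\[
\E\big[W\av{\sigma_A}_{\cG\setminus B}\,\big|\,(t_e)_{e\in B}\big]\le\E\big[W\,\big|\,(t_e)_{e\in B}\big]\;\E\av{\sigma_A}_{\cG\setminus B}.
\]
Take expectations and use $\av{\sigma_A}_{\cG\setminus B}\le\av{\sigma_A}$.
\end{proof}

Lemma \ref{lem:dec} applies to $W=\rho(\gamma)$, with $B=\bar\gamma$. If $\gamma'$ is a trail in $\cG\setminus\bar\gamma$, it also applies to $W=\rho(\gamma)\rho_{\cG\setminus\bar\gamma}(\gamma')$, with $B=\bar\gamma\cup\bar\gamma'$, because the two ratios in \eqref{eq:rho} telescope. The lemma plays the part that the van den Berg--Kesten inequality \cite{BK} plays in percolation.

\subsection{Proof of Theorem \ref{th:key}}

\begin{proof}[Proof of \eqref{eq:keyM}]
For $x\ne y$, Lemma \ref{lem:exp} with $A=\{x,y\}$ reads
\[
\av{\sigma_x\sigma_y}=K(x,y)+\sum_{\gamma\in\cT(x,g;\{y,g\})}\rho(\gamma)\,\av{\sigma_y}_{\cG\setminus\bar\gamma}.
\]
Take expectations and apply Lemma \ref{lem:dec} to each term of the sum. Since $\cT(x,g;\{y,g\})\subset\cT(x,g;\{g\})$, formula \eqref{eq:onepoint} gives
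\[
\E\av{\sigma_x\sigma_y}\le\E K(x,y)+\E\av{\sigma_x}\,\E\av{\sigma_y}.
\]
This also holds for $x=y$, because $K(x,x)=1$. Summing over $x$ and $y$ and using Lemma \ref{lem:K} proves \eqref{eq:keyM}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:key4}]
When $h=0$, trails ending at $g$ have weight zero, and Lemma \ref{lem:exp} gives $\av{\sigma_x\sigma_y}=K(x,y)$. Let $A$ consist of four distinct points and let $x\in A$. By Lemmas \ref{lem:exp} and \ref{lem:dec},
\[
\E\av{\sigma_A}\le\sum_{w\in A\setminus\{x\}}\E\av{\sigma_x\sigma_w}\;\E\av{\sigma_{A\setminus\{x,w\}}}.
\]
So the averaged four--point function is at most the sum, over the three pairings, of the products of averaged two--point functions. The same is true if two of the four points coincide, since then one of the three non--negative products already equals the four--point function. Summing over the four points gives \eqref{eq:key4}.
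\end{proof}

\begin{proof}[Proof of \eqref{eq:keyU}]
Fix $e=\{x,y\}\in E$, with $x$ the lexicographically smaller endpoint, and let $e'\in E$ be disjoint from $e$. Expand $\av{\sigma_e\sigma_{e'}}$ by Lemma \ref{lem:exp}, starting from $x$, with $T=\{y,g\}\cup e'$. If the trail $\gamma$ ends at $g$, the remaining factor is $\av{\sigma_y\sigma_{e'}}_{\cG\setminus\bar\gamma}$. We expand it again, starting from $y$, with $T'=\{g\}\cup e'$. This gives
\[
\av{\sigma_e\sigma_{e'}}=S_{e'}+R_{e'},
\]
where $R_{e'}$ collects the terms in which one of the trails ends in $e'$, and
\begin{align*}
S_{e'}={}&\sum_{\gamma\in\cT(x,y;T)}\rho(\gamma)\,\av{\sigma_{e'}}_{\cG\setminus\bar\gamma}\\
&+\sum_{\gamma\in\cT(x,g;T)}\ \sum_{\gamma'\in\cT_{\cG\setminus\bar\gamma}(y,g;T')}\rho(\gamma)\,\rho_{\cG\setminus\bar\gamma}(\gamma')\,\av{\sigma_{e'}}_{\cG\setminus(\bar\gamma\cup\bar\gamma')} .
\end{align*}
The same two steps applied to $\av{\sigma_e}$ give the same expression, with $\sigma_{e'}$ replaced by $1$ and with $T,T'$ replaced by the smaller sets $\{y,g\},\{g\}$. Hence Lemma \ref{lem:dec} yields
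\begin{equation}\label{eq:S}
\E S_{e'}\le\E\av{\sigma_e}\,\E\av{\sigma_{e'}}.
\end{equation}

In $R_{e'}$ we bound the remaining spin correlations by $1$:
\[
R_{e'}\le\sum_{w\in e'}\Big(K(x,w)+\sum_{\gamma\in\cT(x,g;\{w,g\})}\rho(\gamma)\,K_{\cG\setminus\bar\gamma}(y,w)\Big).
\]
A trail $\gamma$ in the last sum does not visit $w$, so $\{w,g\}\in\cG\setminus\bar\gamma$. Each $w$ belongs to at most $2d$ edges $e'$. We can therefore sum over $w$ at fixed $\gamma$ by Lemma \ref{lem:K}, and then over $\gamma$ by \eqref{eq:onepoint}:
\begin{equation}\label{eq:R}
\sum_{e':\,e'\cap e=\emptyset}R_{e'}\le2d\,\theta\Big(\av{\sigma_x}+\sum_{\gamma\in\cT(x,g;\{g\})}\rho(\gamma)\av{\sigma_y}_{\cG\setminus\bar\gamma}\Big)\le4d\,\theta\av{\sigma_x}.
\end{equation}

Fewer than $4d$ edges $e'\in E$ meet $e$, and for each of them $\av{\sigma_e\sigma_{e'}}\le1\le\theta\av{\sigma_x}$, because $\av{\sigma_x}\ge\tanh h$. Together with \eqref{eq:S} and \eqref{eq:R}, this shows that
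\[
\sum_{e'\in E}\Big(\E\av{\sigma_e\sigma_{e'}}-\E\av{\sigma_e}\,\E\av{\sigma_{e'}}\Big)\le8d\,\theta\,\E\av{\sigma_x}.
\]
Each $x$ is the smaller endpoint of at most $d$ edges, so summing over $e$ gives \eqref{eq:keyU}.
\end{proof}

\appendix
\section{The non--disordered Ising model}\label{app:pure}

Consider the ratio
\[
Q(t)=\frac{m^*(\beta_c+t)^2}{t^2\,\chi(\beta_c-t)} .
\]
By \eqref{eq:mchi}, for every law satisfying \eqref{eq:hyp} with $0<\beta_c<\infty$, it stays bounded as $t\searrow0$. We recall how it behaves when $J$ is constant. Nothing in this appendix is used in the proofs, and the statements for $d=3$ and $d=4$ are numerical or field theoretic results, not theorems.

\begin{itemize}
\item {\sl The case $d=2$.} The exact solution gives $m^*\asymp t^{1/8}$ and $\chi\asymp t^{-7/4}$ \cite{McCoy}, so $Q\asymp1$. Our bound is compatible with the pure behavior, in agreement with the prediction that disorder is marginally irrelevant.
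\item {\sl The case $d=3$.} The conformal bootstrap \cite{KPSV} gives $\hb\approx0.3264$, $\hg\approx1.2371$ and $\hd\approx4.790$. Thus $Q(t)$ diverges like $t^{-0.110}$, and all three inequalities in \eqref{eq:exp} fail.
\item {\sl The case $d=4$.} The renormalization group \cite{WR} gives $m^*\asymp t^{1/2}|\log t|^{1/3}$ and $\chi\asymp t^{-1}|\log t|^{1/3}$, so $Q\asymp|\log t|^{1/3}$. Since \eqref{eq:mchi} loses no logarithmic factor, it excludes this behavior too in the presence of disorder.
\item {\sl The case $d\ge5$.} Here $m^*\asymp t^{1/2}$ and $\chi\asymp t^{-1}$ \cite{A82,AF}, so again $Q\asymp1$.
\end{itemize}

The pure behavior is thus ruled out in $d=3$ and $d=4$, which are exactly the dimensions in which bond disorder is expected to be relevant.

\end{document}
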